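# The fractal uncertainty principle without the regularity constant, in one and higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a fractal uncertainty principle for the hyperbolic phase $\log|x-y|$ in every dimension $d$, for all regular sets whose dimension does not much exceed the critical value $d/2$, with an exponent depending only on $d$. In odd dimensions the exponent is explicit: at the critical value it is $1/48$, and $1/24$ on the line. Consequently, convex cocompact hyperbolic manifolds at the pressure threshold, or slightly beyond it, have an essential spectral gap whose size depends only on their dimension.

**Keywords.** Fractal uncertainty principle, regular sets, additive energy, spectral gaps.

## 1. Introduction

Our subject is the role of the regularity constant in the fractal uncertainty principle. Write $N(E,r)$ for the least number of balls of radius $r$ that cover $E\subset\mathbb R^d$, and $E_h$ for the $h$-neighbourhood of $E$.

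**Definition 1.1** (Upper regular sets). A set $X\subset\mathbb R^d$ is *upper $\delta$-regular* on scales $[h,1]$ with constant $C\ge1$ if
$$N(X\cap B(x,r_1),r_2)\le C(r_1/r_2)^\delta\qquad\text{for all }x\in\mathbb R^d,\ h\le r_2\le r_1\le1.$$

Every $\delta$-regular set in the sense of [CT, Definition 1.1] has this property, with constant $O_d(C^2)$. Increasing $\delta$ weakens the condition.

Let $\Phi(x,y)=\log|x-y|$, and let $\chi$ be smooth and compactly supported away from the diagonal. Hyperbolic scattering is governed by the operator
$$\mathcal B_hf(x)=(2\pi h)^{-d/2}\int_{\mathbb R^d}e^{i\Phi(x,y)/h}\chi(x,y)f(y)\,dy .$$
For upper $\delta$-regular $X,Y$, the $L^2$ operator norm obeys the trivial bound
$$\|1_{X_h}\mathcal B_h1_{Y_h}\|\lesssim h^{\max(d/2-\delta,\,0)}.$$
This gives no decay once $\delta\ge d/2$.

Decay at $\delta=1/2$ on the line was first obtained by Dyatlov and Zahl [DZ], through additive energy. Cladek and Tao [CT] made the exponent polynomial in $C$, and treated the Fourier transform for $\delta$ near $d/2$ in all odd dimensions. Bourgain and Dyatlov [BD2] treated all $\delta<1$ on the line. Further higher-dimensional results assume line porosity [Co] or nonorthogonality [BLT].

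In these results the exponent degenerates as the regularity or porosity constants worsen. For the Fourier transform this cannot be avoided [DJ, Proposition 3.17], and in even dimensions orthogonal subspaces rule out any decay at $\delta=d/2$.

Cohen and Dyatlov [CD1, CD2] recently discovered that on the line a nonlinear phase removes the dependence on $C$. Their condition is
$$\partial_x\partial_y\Phi\ne0,\qquad \partial_x\partial_y\log|\partial_x\partial_y\Phi|\neq0. \tag{1.1}$$
At $\delta=1/2$ they obtain the exponent $1/64$. The revised version of [CD1] gives a spectral gap $\frac25-\frac34\delta$ for $\frac25<\delta<\frac8{15}$, which is $1/40$ at $\delta=1/2$. Our first result improves the exponent and the range above $1/2$, and extends to all odd dimensions with absolute constants.

**Theorem 1.2** (Explicit exponents in odd dimensions). *Let $d$ be odd and $\delta\ge d/2$. Put*
$$\beta=\frac{3-5\delta}{12}\quad(d=1),\qquad\beta=\frac{1-9(2\delta-d)}{48}\quad(d\ge3),$$
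*and assume $\beta>0$. If $X,Y$ are upper $\delta$-regular on scales $[h,1]$ with constant $C$, then for every $\varepsilon>0$*
$$\|1_{X_h}\mathcal B_h1_{Y_h}\|\lesssim_{C,\delta,\chi,\varepsilon}h^{\beta-\varepsilon}.$$
*When $d=1$, $\Phi$ may be any smooth real phase obeying (1.1) near the support of $\chi$.*

The proof uses no sum-product or projection theorem. If the norm is large, we obtain many incidences between points of $Y\times Y$ and a family of curved tubes. One can slide a point along its tube, or rotate the tube about the point, and at most pairs of scales these two motions are almost independent. Their commutator then equidistributes a subspace of dimension at least $(d+1)/2$, which is more than $Y$ can accommodate.

This use of commutators is modelled on the high entropy method of Einsiedler and Katok [EK]. The resulting incidence bound is in the spirit of the spread-out Furstenberg theorems of [OS, CSWZ].

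In even dimensions the commutators may fill only $d/2$ dimensions, and a different argument is needed. It works for all $d$.

**Theorem 1.3** (Uniform exponent in every dimension). *For every $d\ge1$ there is $\beta_d>0$ with the following property. If $\delta\le d/2+\beta_d$, and $X,Y\subset\mathbb R^d$ are upper $\delta$-regular on scales $[h,1]$ with constant $C$, then*
$$\|1_{X_h}\mathcal B_h1_{Y_h}\|\lesssim_\chi C\,h^{\beta_d}.$$

Thus $C$ leaves the exponent and becomes a linear factor. The theorem includes the even dimensions, which [CT] leaves untreated, and the sets may contain circles or spheres.

As in [CD1, CD2], we pass to an additive energy and then use the variation of the mixed Hessian of $\Phi$. The pieces of $Y$ turn out to be approximate groups that are almost invariant under products of two reflections. He's sum-product theorem [He] then forces $X$ and $Y$ to lie near one sphere of dimension $d/2$. We show that $Y$ must stay tangent to this sphere down to the finest scales, and this contradicts Plancherel's theorem.

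We do not reach the full range $\delta<d$, and we have no explicit value of $\beta_d$ for even $d$.

### 1.1. Application to spectral gaps

Let $\Gamma\backslash\mathbb H^{d+1}$ be convex cocompact, with limit set of dimension $\delta$. It has an *essential spectral gap* $\beta$ if it has only finitely many resonances $s$ with $\operatorname{Re}s\ge d/2-\beta$. The Patterson–Sullivan bound gives a gap only below the pressure threshold $\delta=d/2$.

**Corollary 1.4** (Uniform spectral gaps).

*(i) If $\delta\le d/2+\beta_d$, there is an essential spectral gap of every size less than $\beta_d$.*

*(ii) If $d$ is odd and $\delta\ge d/2$, there is an essential spectral gap of every size less than the $\beta$ of Theorem 1.2.*

*In particular, every even-dimensional convex cocompact hyperbolic manifold with $\delta\le d/2$ has an essential spectral gap of every size less than $1/48$.*

For $d\ge2$, the earlier gaps at the threshold depend on the manifold [St, DZ, BLT]. Those beyond it assume that the limit set contains no circle, or that $\Gamma$ is quasi-Fuchsian, and depend on its porosity [Ta, JZZ]. For surfaces with $0<\delta\le1/2$, a gap depending only on $\delta$ goes back to [BD1].

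### 1.2. Notation and normalization

Implied constants may always depend on $d$. We write $e(t)=e^{2\pi it}$, and $R_p$ for the reflection in $p^\perp$. Put
$$\xi(x,y)=\partial_x\Phi(x,y),\qquad A(x,y)=\partial_y\xi(x,y).$$
For the hyperbolic phase, $\xi=(x-y)/|x-y|^2$ and $A=-|x-y|^{-2}R_{x-y}$.

A Möbius map changes $\Phi$ by a function of $x$ plus a function of $y$. After a partition of unity and a similarity, we may therefore assume that $x$ and $y$ range over two balls of small radius $c_0=c_0(d)$ whose centres are at unit distance. For a general phase on the line we simply localize to small intervals.

## 2. The odd-dimensional case: reduction to an incidence problem

Fix $C,\delta,\chi,\Phi$ as in Theorem 1.2, and allow all constants to depend on them. Put
$$\eta=d-\delta,\qquad\zeta=2\delta-d,\qquad\gamma=\frac{d+1}2-\delta=\frac{1-\zeta}2 .$$
Suppose that the norm is at least $h^{\beta'}$ along a sequence $h\to0$, with $X,Y$ allowed to vary. We must show that $\beta'\geq\beta$.

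Let $M$ be a large integer, held fixed as $h\to0$. Logarithms and entropies are to base $M$, and $\varepsilon_M$ denotes any quantity that tends to zero as $M\to\infty$. We write $h=M^{-2n}$. (For general $h$ one dilates all the grids below by a factor in $(1/M,1]$. This changes only constants that are allowed to depend on $M$.) A cube of *depth* $k$ is a cube of the grid of side $M^{-k}$, and $z_k$ is the corner of the depth $k$ cube containing $z$.

Let $\mathcal X,\mathcal Y$ be the sets of corners of the depth $n$ cubes meeting $X_h,Y_h$. Let $p(x,y)$ and $q(x,y)$ be the points of $\mathbb Z^d$ nearest to $M^n\partial_x\Phi/2\pi$ and $M^n\partial_y\Phi/2\pi$. For functions on $[0,1]^d$, put $\hat g(p)=\int g(u)e(p\cdot u)\,du$. Localization at the scale $h^{1/2}$, as in [BD2], gives the following.

**Lemma 2.1.** *There are functions $g_x$ $(x\in\mathcal X)$ and $f_y$ $(y\in\mathcal Y)$ on $[0,1]^d$, with $\sum\|g_x\|_2^2\le1$ and $\sum\|f_y\|_2^2\le1$, such that*
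$$\sum_{x,y}|\hat g_x(p(x,y))|\,|\hat f_y(q(x,y))|\gtrsim h^{\beta'}.$$
*Each $g_x$ is supported on a set $S_x$ of measure $O(M^{-\eta n})$ that is upper $\delta$-regular on $[M^{-n},1]$ with constant $O(1)$. The same holds for $f_y$.*

*Proof.* Take unit functions on $X_h$ and $Y_h$ that nearly realize the norm. Restrict them to the depth $n$ cubes and rescale isometrically. By Taylor's theorem, the rescaled kernel on a pair of cubes is $e(p\cdot u+q\cdot v)$ times a function of $(u,v)$ with uniformly bounded derivatives. Expand this function in a Fourier series on a larger cube. The coefficients decay rapidly, uniformly in $x,y$, so one mode accounts for a fixed proportion of the sum. Absorb that mode into $g_x$ and $f_y$. ∎

Call a set *thin at depth $k$* if its intersection with each depth $k$ cube lies within $2M^{-k-1}$ of an affine subspace of dimension $(d-1)/2$. The next lemma is a version of the submultiplicativity in [DJ].

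**Lemma 2.2.** *If $S\subset\mathcal Y$ is thin at $N$ of the depths $0,\dots,n-1$, then*
$$\sum_{y\in S}|\hat g_x(p(x,y))|^2\le M^{\varepsilon_Mn-\gamma N}\|g_x\|_2^2 .$$
*The same holds with the roles of $x$ and $y$ exchanged.*

*Proof.* The map $y\mapsto M^{-n}p(x,y)$ is bi-Lipschitz up to errors $O(M^{-n})$. After splitting and modulating, we may assume $p=\sum_{i=1}^np_iM^{i-1}$ with digits $p_i\in\{0,\dots,M-1\}^d$. If $S$ is thin at depth $k$, then $p_{n-k}$ takes $O(M^{(d-1)/2})$ values once the higher digits are fixed.

Let $u_i$ be the base $M$ digits of $u$, and let $t_i$ be the fractional part of $M^iu$. Then
$$e(p\cdot u)=\prod_{i=1}^n e(p_i\cdot u_i/M)\ \prod_{i=1}^ne\big((p_i/M)\cdot t_i\big).$$
Expanding the second product in power series writes it as a sum of products $\phi(p)\psi(u)$ with $|\phi|,|\psi|\le1$ and total coefficient at most $e^{2\pi dn}$. So we may discard it.

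The remaining kernel applies the unitary Fourier transform of $(\mathbb Z/M)^d$ successively to $u_n,u_{n-1},\dots,u_1$. At the step $u_i\to p_i$, freeze $u_1,\dots,u_{i-1}$ and $p_{i+1},\dots,p_n$. The input is supported on $O(M^\delta)$ digits, and we need only the output digits that occur in $S$. The squared norm of the step is at most $1$. At a thin depth it is $O(M^{\delta+(d-1)/2-d})=O(M^{-\gamma})$. Multiply these bounds. ∎

By pigeonholing, there is $E\subset\mathcal X\times\mathcal Y$ on which $|\hat f_y(q)|\sim\alpha_1$ and $|\hat g_x(p)|\sim\alpha_2$, on which $p(x,\cdot)$ and $q(\cdot,y)$ are injective, and for which
$$\#E\,\alpha_i^2=M^{-\ell_in},\qquad \ell_i\ge-o(1),\qquad\ell_1+\ell_2\le4\beta'+o(1). \tag{2.1}$$
By symmetry we may assume $\ell_2\le\ell_1$.

Consider the triples $(x,y,y')$ with $(x,y),(x,y')\in E$, and put $s=p(x,y')-p(x,y)$. We call $(x,s)$ the *tube* and $(y,y')$ the *point* of the triple. Give the triple the weight $|\widehat{1_{S_x}}(s)|/\#E$. For suitable unimodular $c(x,y)$, Cauchy–Schwarz gives
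$$\#E\,\alpha_2\lesssim\sum_x\int g_x(u)\sum_yc(x,y)e(p(x,y)\cdot u)\,du\le\Big(\sum_{x,y,y'}|\widehat{1_{S_x}}(s)|\Big)^{1/2}.$$
So the total weight is $\gtrsim M^{-\ell_2n}$.

Losing a power of $n$, restrict to triples with $M^{-v-1}<|y-y'|\le M^{-v}$ for one $v$, and with each of $x$, $y$, $y'$, $M^v(y'-y)$ in a fixed ball of radius $1/n$. If the diagonal $y=y'$ dominates, put $v=n$. In that case the geometry below is not needed, and we take $e_1$ arbitrarily.

**The geometry of tubes.** Let $\Psi(x,y,y';y_0)$ be the solution $y_1$ of
$$\xi(x,y_1)-\xi(x,y_0)=\xi(x,y')-\xi(x,y).$$
It slides $y'$ along the tube as $y$ moves to $y_0$. Its derivative in $y_0$ at $y_0=y$ is the slope $\Theta=A(x,y')^{-1}A(x,y)$.

The difference $\Psi(x,y,y';y_0)-\Psi(x_0,y,y';y_0)$ vanishes when $x=x_0$, when $y=y_0$, and when $y=y'$. It is therefore trilinear in $x-x_0$, $y-y_0$, $y'-y$, with smooth coefficients. For $|x-x_0|+|y-y_0|=o(1)$ we obtain
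$$\Psi(x,y,y';y_0)-\Psi(x_0,y,y';y_0)=M^{-v}(\Omega+o(1))(x-x_0,\,y-y_0). \tag{2.2}$$
Here $\Omega(a,b)=-M^v(a\cdot\partial_x\Theta)b$, evaluated at one fixed triple.

To compute $\Omega$, write
$$\{a,b\}_w=\langle a,b\rangle w+\langle a,w\rangle b-\langle b,w\rangle a,\qquad w(y)=-\xi(x,y).$$
Differentiation gives $a\cdot\partial_xw=2\langle a,w\rangle w-|w|^2a$, and hence $(a\cdot\partial_xA)b=2\{a,Ab\}_w$. It follows that
$$\Omega(a,b)=\Lambda_2\{a,\Lambda_1b\}_{e_0}.$$
Here $e_0$ is the unit vector along $w(y)-w(y')$, the matrices $\Lambda_1,\Lambda_2$ are conformal with norms $\sim_M1$, and $\Lambda_2\Lambda_1$ is a multiple of $\Theta$ at the fixed triple.

Let $e_1,e_2$ be the unit vectors along $\Lambda_1^{-1}e_0$ and $\Lambda_2e_0$. Then:

* **(G1)** $\langle\Omega(a,b),e_2\rangle$ is a nonzero multiple of $\langle a,\Lambda_1b\rangle$.
* **(G2)** If $\langle b,e_1\rangle\neq0$, then $a\mapsto\Omega(a,b)$ is invertible.
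* **(G3)** $\langle\Theta b,e_2\rangle$ is a multiple of $\langle b,e_1\rangle$.

For (G2), note that $a\mapsto\{a,b\}_{e_0}$ has eigenvalues among $\pm|b|$ and $-\langle b,e_0\rangle$. For a general phase on the line, (1.1) gives $|\partial_x\Theta|\sim|y-y'|$, so the same description holds.

**Removing predictable digits.** Let $c=1/\ln M$, and let $L$ be the integer, depending on $M$, that Proposition 3.1(i) will provide. For $0\le k<n$, consider three kinds of event.

* $(U_k)$: $M^k(x-x_k)$ is within $2/M$ of an affine $(d-1)/2$-plane chosen as a function of $(y,y',x_k)$.
* $(V_k)$: $M^k(y-y_k)$ is within $2/M$ of an affine $(d-1)/2$-plane chosen as a function of $(x,s,y_k)$.
* $(W_k)$: $M^k\langle y-y_k,e_1\rangle$ is within $2M^{-L}$ of a number chosen as a function of $(x,s,y_k)$.

If an unused event can be chosen to carry more than a proportion $c$ of the current weight, restrict to it and mark it as used. This stops after at most $3n$ steps. The final set $\mathcal G$ of triples has weight at least $M^{-(\ell_2+\varepsilon_M)n}$.

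From now on $(x,y,y')$ is a random triple of $\mathcal G$, drawn in proportion to weight. Let $U,V,W$ be the sets of $k$ for which the respective event is unused. A used event holds surely. An unused event has probability at most $c$ for every choice of the function, and hence also for every randomized choice. Put
$$N_U=n-\#U,\qquad N_V=n-\#V,\qquad Z_1=\zeta+2\ell_2,\qquad Z_2=\zeta+\ell_1+3\ell_2 .$$

**Proposition 2.3.** *We have*
$$\gamma(v+N_U+N_V)\le(Z_2+\varepsilon_M)n, \tag{2.3}$$
$$I(y;x,s),\ I(y';x,s)\le(Z_1+\varepsilon_M)n. \tag{2.4}$$

*Proof.* By Cauchy–Schwarz, the squared weight of $\mathcal G$ is at most $(\#E)^{-2}\,\#\mathcal G\sum_{\mathcal G}|\widehat{1_{S_x}}(s)|^2$.

For a fixed tube, the set of $y$ that occur is thin at $N_V$ depths. By Lemma 2.2 it has $O(\alpha_2^{-2}M^{\varepsilon_Mn-\gamma N_V}\|g_x\|_2^2)$ elements. Plancherel's theorem now gives
$$\sum_{\mathcal G}|\widehat{1_{S_x}}(s)|^2\lesssim\alpha_2^{-2}M^{\varepsilon_Mn-\eta n-\gamma N_V}.$$
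For a fixed point, the set of $x$ that occur is thin at $N_U$ depths. Each $y$ has $O(M^{\delta(n-v)})$ possible partners $y'$. Hence
$$\#\mathcal G\lesssim\alpha_1^{-2}M^{\varepsilon_Mn+\delta(n-v)-\gamma N_U}.$$
Combining these bounds with (2.1) and $\delta\ge\gamma$ gives (2.3).

For (2.4), let $E_x$ be the fibre of $E$ over $x$. The triples whose tube carries at most $F$ triples of $\mathcal G$ have weight at most
$$(\#E)^{-1}\sum_x(F|S_x|)^{1/2}\,\#E_x\lesssim(FM^{-\eta n})^{1/2}.$$
For a suitable $F=M^{(\eta-2\ell_2-\varepsilon_M)n}$ they have probability $o(1)$. Given the tube, the triple is uniformly distributed, and $y,y'$ determine each other. So
$$H(y\mid x,s)=H(y'\mid x,s)\ge(\eta-2\ell_2-\varepsilon_M)n.$$
Since $H(y),H(y')\le\delta n+O(1)$, (2.4) follows. ∎

## 3. The odd-dimensional case: saturation

In this section and the next, constants may depend on $M$. Let $R=\lfloor n^{1/4}\rfloor$. Call a pair of depths $(\kappa,u)$ *admissible* if $\kappa,u\ge R$ and
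$$j:=v+\kappa+u\le n-2R.$$
For such a pair put
$$a=M^u(x_{u+R}-x_u),\qquad b=M^\kappa(y_{\kappa+R}-y_\kappa),$$
$$\hat y=\Psi(x,y,y';y_\kappa),\qquad z=M^j\Psi(x_u,y,y';y_\kappa).$$
The variable $z$ is determined by the point and $x_u$. The variable $\hat y$ is determined, up to $O(M^{-n})$, by the tube and $y_\kappa$. By (2.2),
$$M^j\hat y=z+\Omega(a,b)+o(1). \tag{3.1}$$

Let $\omega_0$ be independent and uniform in $[0,1]^d$. Define
$$\mathcal F_{\kappa,u}=\big(\omega_0,\ x_u,\ y_\kappa,\ (\hat y+\omega_0)_j\big),$$
$$\mathcal F'_{\kappa,u}=\big(\omega_0,\ x_u,\ y_\kappa,\ (\xi(x_u,y')-\xi(x_u,y)+\omega_0)_j\big).$$
The first increases with $u$ for fixed $\kappa$. The second increases with $\kappa$ for fixed $u$. Call an admissible pair *stable* if
$$I(b;\mathcal F_{\kappa,u+R}\mid\mathcal F_{\kappa,u-R})\le n^{-1/4}\quad\text{and}\quad I(a;\mathcal F'_{\kappa+R,u}\mid\mathcal F'_{\kappa-R,u})\le n^{-1/4}.$$
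By the chain rule, the first information sums over $u$ to at most $2R\,H(b)\le2dR^2$. The second sums over $\kappa$ to at most the same amount. Thus only $O(n^{7/4})$ admissible pairs are unstable.

Call $\kappa\ge R$ *good* if at most $n^{7/8}$ admissible pairs $(\kappa,u)$ are unstable. All but $o(n)$ depths are good.

**Proposition 3.1** (Saturation). *Let $(\kappa,u)$ be stable, with $u\in U$.*

*(i) If $L$ is large enough in terms of $M$, and $\kappa\in V$, then*
$$H(\langle\hat y,e_2\rangle_j\mid x_u,y_\kappa,\hat y_{j-L})\ge(1-\varepsilon_M)L.$$

*(ii) If $L'$ is large enough in terms of $M$ and $L$, and $\kappa\in W$, then*
$$H(\hat y_j\mid x_u,y_\kappa,\hat y_{j-L'})\ge\Big(\frac{d+1}2-\varepsilon_M\Big)L'.$$

*Proof.* Let $D=M^L$ in case (i) and $D=M^{L'}$ in case (ii). Constants in this proof are independent of $D$, and $n\to\infty$ with $D$ fixed.

Take independent $\mathsf n$ uniform in $[0,1]^d$ and $\omega$ uniform in $\{0,\dots,D-1\}^d$. Put
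$$w=z+\mathsf n,\qquad w'=w+\Omega(a,b).$$
Let $G$ consist of $x_u$, $y_\kappa$, $\omega$ and the cube of the grid $D\mathbb Z^d+\omega$ containing $w$. Define $G'$ in the same way from $w'$. Then $\mathbf P(G\ne G')\lesssim1/D$.

*Step 1: independence.* We claim that, up to an average error $o(1)$ in total variation,
$$a\text{ is independent of }(b,w)\text{ given }G,\qquad b\text{ is independent of }(a,w')\text{ given }G'. \tag{3.2}$$

Given $x_u,y_\kappa$, the quantity $\xi(x_u,y')-\xi(x_u,y)$ is a bi-Lipschitz function of $M^{-j}z$. So $\mathcal F'_{\kappa+R,u}$ determines $b$, and determines $z$ up to $O(M^{-R})$. Because of the noise $\mathsf n$, we can simulate $(G,b,w)$ from $\mathcal F'_{\kappa+R,u}$ and independent randomness, with error $o(1)$.

In the other direction, $G$ determines $z$ up to $O(D)$. Because of the random shift, $(G,\omega_0)$ determines $\mathcal F'_{\kappa-R,u}$ with probability $1-o(1)$.

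By stability and Pinsker's inequality, the law of $a$ given $\mathcal F'_{\kappa+R,u}$ is therefore close on average to a function of $(G,\omega_0)$. Averaging out $\omega_0$ gives the first claim. The second follows in the same way from $\mathcal F$, since $w'=M^j\hat y+\mathsf n+o(1)$ by (3.1).

*Step 2: the commutator.* For a value $g$ of $G$, let $\mu_g,\nu_g$ be the conditional laws of $a,b$, and let $\rho_g$ be the conditional density of $w$. By (3.2) and the bound on $\mathbf P(G\ne G')$, there are probability densities $F_b,F'_a$, depending on $g$, such that the conditional law of $(a,b,w)$ is within $\epsilon_g$ of both
$$\mu_g(a)\nu_g(b)F_b(w)\qquad\text{and}\qquad\mu_g(a)\nu_g(b)F'_a(w+\Omega(a,b)),$$
with $\mathbf E\,\epsilon_G\lesssim1/D$. Thus, for independent samples from $\mu_g$ and $\nu_g$,
$$\mathbf E\,\|F_b-F_{b'}(\cdot+\Omega(a,b-b'))\|_1\lesssim\epsilon_g .$$

Apply this along $b_0\to b_1\to b_2\to b_0$, using $a_2,a_1,a_2$ in turn. The total shift is
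$$t=\Omega(a_1-a_2,\,b_1-b_2),$$
which does not involve $b_0$. Averaging over $b_0$ gives
$$\mathbf E_t\|\rho_g-\rho_g(\cdot+t)\|_1\lesssim\epsilon_g. \tag{3.3}$$

*Step 3: nondegeneracy.* The label $G$ is a function of $(y,y',x_u)$ and independent randomness, and $u\in U$. So for $g$ outside a set of probability $O(c)$, the law $\mu_g$ gives mass at most $1/2$ to the open $1/M$-neighbourhood of every $(d-1)/2$-plane.

With probability $1-o(1)$, the label $G'$ is a function of $(x,s,y_\kappa)$ and independent randomness. Also $\mathbf P(G\ne G')\le c$ for large $D$. So in case (i) the same conclusion holds for $\nu_g$. In case (ii), outside a set of probability $O(c)$, the law $\nu_g$ gives mass at most $1/2$ to every slab $\{|\langle b,e_1\rangle-\tau|<M^{-L}\}$.

Put $m=(d+1)/2$. For such $g$, the differences of points of $\operatorname{supp}\mu_g$ span at least $m$ dimensions.

* In case (i) the same is true of $\nu_g$. Two subspaces of dimension at least $m$ cannot be orthogonal, so (G1) gives $\mathbf E|\langle t,e_2\rangle|>0$.
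* In case (ii), (G2) shows that the support of $t$ spans at least $m$ dimensions. So $\mathbf E|t_1\wedge\dots\wedge t_m|>0$ for independent copies $t_i$ of $t$.

The conditions on $\mu_g,\nu_g$ are closed under weak limits, and $(\Lambda_1,\Lambda_2,e_0)$ lies in a compact set. Both expectations are therefore $\gtrsim1$. The constant depends on $M$ in case (i), and on $M,L$ in case (ii).

*Step 4: entropy.* Consider case (ii). By Step 3, (3.3) and Markov's inequality, for $g$ outside a set of probability $O(c)$ there are bounded $t_1,\dots,t_m$ with
$$|t_1\wedge\dots\wedge t_m|\gtrsim1,\qquad\|\rho_g-\rho_g(\cdot+t_i)\|_1\lesssim1/D .$$
Conditionally on $G=g$, add to $w$ independent uniform variables on $[0,1]^d$ and on each of the segments $[0,t_i]$. The resulting density $\rho^*$ satisfies $\|\partial_{t_i}\rho^*\|_1\lesssim1/D$.

Use coordinates along $t_1,\dots,t_m$ and along their orthogonal complement. On each line, the supremum of $\rho^*$ is at most its total variation. By Jensen's inequality, the differential entropy of the $t_i$ coordinate given all the others is therefore at least $\log D-O(1)$. The complementary coordinates have differential entropy at least $-O(1)$, because of the added noise. The chain rule gives differential entropy at least $m\log D-O(1)$ in total.

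Since all the added variables are bounded and $w=M^j\hat y+O(1)$, we conclude that
$$H(\hat y_j\mid G)\ge(1-O(c))\,m\log D-O(1).$$
Finally, $G$ determines $x_u$ and $y_\kappa$, and determines $\hat y_{j-L'}$ up to $O(1)$ possibilities. This proves (ii) for large $L'$. Part (i) is the same argument, applied to $\langle w,e_2\rangle$ with a single shift $\langle t,e_2\rangle$. ∎

## 4. The odd-dimensional case: counting scales

We take $L$ and then $L'$ large enough that the $O(1)$ errors below are at most $\varepsilon_ML$ and $\varepsilon_ML'$ respectively.

**Lemma 4.1.** *Fix $\kappa$, and let $\mathcal J$ be a set of depths $j=v+\kappa+u$ with $(\kappa,u)$ stable and $u\in U$.*

*(a) If $\kappa\in W$, or if $d=1$ and $\kappa\in V$, then $\gamma\,\#\mathcal J\le(Z_1+\varepsilon_M)n$.*

*(b) If $\kappa\in V$, and $j-L\notin W$ for all $j\in\mathcal J$, then $\#\mathcal J\le(2Z_1+\varepsilon_M)n$.*

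*Proof.* Let $L_*=L$ or $L'$, according to the part of Proposition 3.1 that applies. Choose an $L_*$-separated subset $\mathcal J^*\subset\mathcal J$ with $L_*\#\mathcal J^*\ge\#\mathcal J$. For $j\in\mathcal J^*$ put
$$T_j=(x_u,y_\kappa,\hat y_j),\qquad T_j^-=(x_u,y_\kappa,\hat y_{j-L_*}),\qquad i_j=I(y;T_j\mid T_j^-).$$
Each $T_j$ is a function of the next $T^-_{j'}$. The last $T_j$ is determined by $(x,s,y_\kappa)$ up to $O(1)$ possibilities. So the chain rule and (2.4) give
$$\sum_{j\in\mathcal J^*}i_j\le I(y;x,s\mid y_\kappa)+O(1)\le(Z_1+\varepsilon_M)n. \tag{4.1}$$

By (3.1), $\hat y=\Psi(x_u,y,y';y_\kappa)+O(M^{-j})$. For fixed $x_u,y$, the main term is a function of $y'$ whose derivative is the identity plus $o(1)$. Conditioning on $y$, which costs $i_j$, we obtain
$$H(y'_j\mid y'_{j-L_*})\ge H(\hat y_j\mid T_j^-)-i_j-O(1), \tag{4.2}$$
$$H(\langle y',e_2\rangle_j\mid y'_{j-L_*})\ge H(\langle\hat y,e_2\rangle_j\mid T_j^-)-i_j-O(1). \tag{4.3}$$

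(a) By upper regularity, the left side of (4.2) is at most $\delta L_*+O(1)$. Proposition 3.1 then gives $i_j\ge(\gamma-\varepsilon_M)L_*$. Sum over $j$ and use (4.1).

(b) The event $(W_{j-L})$ holds surely. So $(x,s,y_{j-L})$ determines $\langle y,e_1\rangle$ up to $O(M^{-j})$. Given the tube, $y'$ is, up to $O(M^{-n})$, a smooth function of $y$ with derivative $\Theta+o(1)$. By (G3), it follows that
$$H(\langle y',e_2\rangle_j\mid y'_{j-L},x,s)=O(1).$$
Comparing with (4.3) and Proposition 3.1(i), we get
$$I(y'_j;x,s\mid y'_{j-L})\ge(1-\varepsilon_M)L-i_j .$$
The left sides sum to at most $I(y';x,s)$. Now use (2.4) and (4.1). ∎

*Proof of Theorem 1.2.* Let $\kappa_0$ and $\kappa_1$ be the least good elements of $V$ and $W$, each taken to be $n$ if there is none. Then $\kappa_0\le N_V+o(n)$, and $W$ has $o(n)$ elements below $\kappa_1$.

Suppose first that $d=1$. Apply Lemma 4.1(a) to the set of all depths available for $\kappa_0$. There are at least $n-v-N_V-N_U-o(n)$ of them, so (2.3) and (2.1) give
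$$\gamma\le Z_1+Z_2+\varepsilon_M=2\zeta+\ell_1+5\ell_2+\varepsilon_M\le2\zeta+12\beta'+\varepsilon_M .$$
Letting $M\to\infty$, we obtain $\beta'\ge(1-5\zeta)/24=(3-5\delta)/12$.

Now let $d\ge3$. Let $\mathcal J_0$ be the set of depths $j\le\kappa_1$ available for $\kappa_0$ with $j-L\notin W$. Let $\mathcal J_1$ be the set of all depths available for $\kappa_1$. Then
$$\#\mathcal J_0\ge\kappa_1-v-N_V-N_U-o(n),\qquad\#\mathcal J_1\ge n-\kappa_1-v-N_U-o(n).$$
Add these inequalities and multiply by $\gamma\le1/2$. Lemma 4.1 and (2.3) give
$$\gamma\le2Z_1+2Z_2+\varepsilon_M\le4\zeta+24\beta'+\varepsilon_M .$$
Hence $\beta'\ge(1-9\zeta)/48$. ∎

## 5. The general case: additive energy and sum-product

We turn to Theorem 1.3. Put $k=d/2$.

A Fourier expansion removes $\chi$. Writing each integral as an average over translates of a net, we bound the norm by $O_\chi(h^k)$ times the supremum of the $\ell^2$ norms of matrices
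$$\big(e^{i\Phi(x,y)/h}\big)_{x\in X,\,y\in Y},$$
where $X,Y$ are now $h$-separated. It suffices to find $\epsilon=\epsilon(d)>0$ such that, for small $h$, this matrix has norm at most $h^{-k+\epsilon}$ whenever $X,Y$ are upper $k$-regular with constant $h^{-\epsilon}$. Indeed, we may then take $\beta_d=\epsilon/3$, using the trivial bound when $C>h^{-\beta_d}$.

Suppose there is no such $\epsilon$. We obtain a sequence $h\to0$, with regularity constants $h^{-o(1)}$ and norms at least $h^{-k+o(1)}$. We pass to subsequences freely, and round scales to powers of two. Write $P\lessapprox Q$ for $P\le h^{-o(1)}Q$, uniformly in auxiliary parameters.

A subset of $X$ or $Y$ is *dense* if it has $\gtrapprox h^{-k}$ elements. A dense set has covering number $\rho^{-k}h^{o(1)}$ at every scale $\rho\in[h,1]$. A pair of sets is *resonant* if
$$\Big|\sum_{x,y}f(x)g(y)e^{i\Phi(x,y)/h}\Big|\gtrapprox h^{-d}\qquad\text{for some }|f|,|g|\le1.$$

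**Lemma 5.1.**

*(i) The pair $(X,Y)$ is resonant.*

*(ii) If $(X,Y)$ is resonant, then $Y$ has a dense subset $Y'$ such that $(X,Y'')$ is resonant for every dense $Y''\subset Y'$. The same holds for $X$.*

*(iii) Given finitely many scales $r$, a resonant pair can be pruned to a resonant pair in which every occupied grid cube of side $r$ has $\gtrapprox(r/h)^k$ points.*

*Proof.* Let $T$ be the matrix, and take a unit vector $g_0$ with $\|Tg_0\|_2\gtrapprox h^{-k}$. Since $\|Tg_0\|_\infty\lessapprox h^{-k/2}$, we have $\|Tg_0\|_1\gtrapprox h^{-3k/2}$. So some $|f|\le1$ has $\|T^tf\|_2\gtrapprox h^{-3k/2}$. Since $\|T^tf\|_\infty\lessapprox h^{-k}$, this gives $\|T^tf\|_1\gtrapprox h^{-2k}$, which is (i).

For (ii), keep the $y$ at which $|T^tf(y)|$ is at least half its average. For (iii), repeatedly delete cubes that have fewer than $h^{\epsilon'}(r/h)^k$ points, with $\epsilon'\to0$ slowly. This removes a negligible part of the sum. ∎

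Fix a positive power $K$ of $1/h$, and a scale $r$ with $K^3h\le r\le K^{-2}$. Put $r'=Kh/r$, which lies in the same range. Prune a resonant pair at the scales $r'$, $r$ and $r/K$.

Let $I$ run over the occupied cubes of side $r'$ for $X$, and $J$ over those of side $r$ for $Y$. Choose $x_I\in X\cap I$ and $y_J\in Y\cap J$, and put $A_{IJ}=A(x_I,y_J)$. Let $\mu_I,\nu_J$ be the uniform probability measures on
$$(X\cap I-x_I)/r'\qquad\text{and}\qquad(Y\cap J-y_J)/r.$$
Both give mass $\lessapprox\rho^k$ to balls of radius $\rho\ge1/K$. In this section and the next, $\hat\mu(s)=\int e^{is\cdot a}\,d\mu(a)$.

**Lemma 5.2.**

*(a) For random $I,J$ and independent $b,b'\sim\nu_J$, we have $\mathbf E|\hat\mu_I(KA_{IJ}(b-b'))|\gtrapprox1$.*

*(b) For a proportion $\gtrapprox1$ of the cubes $J$, there are a cube $J'$ with $|y_J-y_{J'}|\gtrapprox1$, a set $H\subset\operatorname{supp}\nu_J$, and a family $\mathcal I\ni I_0$ containing a proportion $\gtrapprox1$ of the cubes $I$, such that*
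$$N(H,1/K)\gtrapprox K^k,\qquad N(H+g_IH,1/K)\lessapprox K^k\quad(I\in\mathcal I).$$
*Here, with $\iota(z)=(z-y_J)/|z-y_J|^2$,*
$$p_I=\iota(x_I)-\iota(y_{J'}),\qquad g_I=\frac{|p_{I_0}|^2}{|p_I|^2}R_{p_I}R_{p_{I_0}} .$$

Since $c_0$ is small, the $p_I$ have comparable lengths, with $1\le|p_I|\lessapprox1$, and make small angles with each other. The map $x_I\mapsto p_I$ is bi-Lipschitz, and $g_{I_0}$ is the identity.

*Proof.* By resonance and Cauchy–Schwarz,
$$\mathbf E_J\mathbf E_x\big|\mathbf E_{y\in J}\,g(y)e^{i\Phi(x,y)/h}\big|^2\gtrapprox1.$$
Expand the square, and split the average in $x$ over the cubes $I$. Write $x=x_I+r'a$, $y=y_J+rb$ and $y'=y_J+rb'$. Up to a term independent of $a$,
$$\frac{\Phi(x,y)-\Phi(x,y')}h=Ka\cdot A_{IJ}(b-b')+O(Kr+Kr').$$
The error is $O(1/K)$, which proves (a).

By Plancherel's theorem, $\int_{|s|\lesssim1}|\hat\mu_I(Ks)|^2\,ds\lessapprox K^{-k}$. Hence the set of bounded $s$ with $|\hat\mu_I(Ks)|\gtrapprox1$ is covered by $\lessapprox K^{d-k}=K^k$ balls of radius $1/K$. By (a) and Cauchy–Schwarz, with an independent copy $(J',c,c')$ of $(J,b,b')$,
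$$\mathbf P\big(|A_{IJ}(b-b')-A_{IJ'}(c-c')|\lesssim1/K\big)\gtrapprox K^{-k}.$$
For each fixed $(I,J,J')$ this probability is $\lessapprox K^{-k}$. So it is $\gtrapprox K^{-k}$ for a proportion $\gtrapprox1$ of the triples. By regularity we may also require $|y_J-y_{J'}|\gtrapprox1$.

Fix $J,J'$ for which a proportion $\gtrapprox1$ of the $I$ qualify, and put $\tilde g_I=A_{IJ}^{-1}A_{IJ'}$. At scale $1/K$, the sets $\operatorname{supp}\nu_J$ and $\tilde g_I\operatorname{supp}\nu_{J'}$ have covering number $\lessapprox K^k$ and mutual additive energy $\gtrapprox K^{3k}$.

Write $P\asymp P'$ if $P$, $P'$ and $P-P'$ all have covering number $K^kh^{o(1)}$ at scale $1/K$. By the Plünnecke–Ruzsa inequalities [TV], this relation is symmetric and transitive, and it controls all bounded sums and differences. It also passes to subsets of covering number $\gtrapprox K^k$.

The Balog–Szemerédi–Gowers theorem [TV] gives $H_I\subset\operatorname{supp}\nu_J$ and $H'_I\subset\operatorname{supp}\nu_{J'}$ with $H_I\asymp\tilde g_IH'_I$. As in [Bo], Cauchy–Schwarz provides $I_0$ such that, for a proportion $\gtrapprox1$ of the $I$, the products $H_I\times H_I'$ and $H_{I_0}\times H'_{I_0}$ share $\gtrapprox K^{2k}$ cubes of side $1/K$. For these $I$,
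$$H_{I_0}\asymp H_I\asymp\tilde g_IH'_I\asymp\tilde g_IH'_{I_0}\asymp\tilde g_I\tilde g_{I_0}^{-1}H_{I_0}.$$
Take $H=H_{I_0}$.

It remains to identify the matrices. Let $\iota'$ be defined like $\iota$, with $y_{J'}$ in place of $y_J$. Then $A_{IJ}=-D\iota(x_I)$ and $A_{IJ'}=-D\iota'(x_I)$ are symmetric. So $\tilde g_I^{\,t}$ is the derivative of $\iota'\circ\iota^{-1}$ at $\iota(x_I)$. This Möbius map has its pole at $\iota(y_{J'})$, so the derivative is $\Lambda|p_I|^{-2}R_{p_I}$ with $\Lambda$ independent of $I$. Hence $\tilde g_I\tilde g_{I_0}^{-1}=g_I$. ∎

We use the following theorem of He.

**Theorem 5.3** [He, Theorem 3]. *Given $m\ge1$, $\kappa>0$ and $\sigma<m$, there is $\epsilon_0>0$ such that the following holds for small $\Delta$. Let $\mathcal A\subset\operatorname{End}(\mathbb R^m)$ and $Z\subset\mathbb R^m$ lie in the balls of radius $\Delta^{-\epsilon_0}$ about the origin. Assume that:*

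1. *$N(\mathcal A,\rho),N(Z,\rho)\ge\Delta^{\epsilon_0}\rho^{-\kappa}$ for all $\rho\ge\Delta$;*
2. *$N(Z,\Delta)\le\Delta^{-\sigma-\epsilon_0}$;*
3. *for each nonzero proper subspace $W$, there are $g\in\mathcal A$ and $w\in W\cap B(0,1)$ with $\operatorname{dist}(gw,W)\ge\Delta^{\epsilon_0}$.*

*Then $N(Z+Z,\Delta)+\max_{g\in\mathcal A}N(Z+gZ,\Delta)\ge\Delta^{-\epsilon_0}N(Z,\Delta)$.*

Below, affine planes count as spheres.

**Proposition 5.4** (Concentration on a sphere). *If a resonant pair $(X,Y)$ exists, then $d$ is even. Moreover, there are $\theta>0$ and a dense $Y''\subset Y$ with the following property. For each $y\in Y''$, some $k$-dimensional sphere passes within $h^\theta$ of $y$ and of every point of a dense subset of $X$.*

*Proof.* Apply Lemma 5.2(b) with $K=h^{-1/10}$ and $r=K^{-2}$. For each resulting $J$, start from $p_0=p_{I_0}$. Choose $p_1,p_2,\dots$ among the $p_I$ greedily, maximizing the distance $\lambda_i$ from $p_i$ to the span of its predecessors. Put $\lambda_d=0$.

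Pigeonhole the sizes of the $\lambda_i$ and pass to a subsequence. We find $m$ and $0<\theta\le1/10$ such that, for a proportion $\gtrapprox1$ of the $J$,
$$\lambda_1,\dots,\lambda_{m-1}\gtrapprox1,\qquad\lambda_m\le h^\theta.$$
All the $p_I$ then lie within $h^\theta$ of $\Pi=\operatorname{span}(p_0,\dots,p_{m-1})$. Their covering number at scale $h^\theta$ is $\gtrapprox h^{-\theta k}$, so $m\ge k$.

If $m=k$, then $d$ is even. The sphere $\iota^{-1}(\iota(y_{J'})+\Pi)$ passes through $y_J$, and within $O(h^\theta)$ of the cubes of $\mathcal I$. This gives the conclusion, after decreasing $\theta$.

Suppose that $m>k$. Fix one $J$, and let $\Delta=h^{\theta/2}$. Replace each $p_I$ by its orthogonal projection $\pi p_I$ to $\Pi$. This changes $g_I$ by $O(\Delta)$, and $g_I$ now preserves $\Pi$ and $\Pi^\perp$. Put
$$\mathcal A=\{g_I|_\Pi:I\in\mathcal I\},\qquad Z=\pi(H-H).$$
By the Plünnecke–Ruzsa inequalities and Ruzsa's covering lemma, $(H-H)+g_I(H-H)$ is covered by $h^{-o(1)}$ translates of $H-H+B(0,O(\Delta))$. Projecting, we get
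$$N(Z+gZ,\Delta)\lessapprox N(Z,\Delta)\qquad\text{for all }g\in\mathcal A. \tag{5.1}$$
The identity belongs to $\mathcal A$, so this bounds $Z+Z$ as well. We check the hypotheses of Theorem 5.3 with $\kappa=m-k\le k$ and $\sigma=k$.

For the first hypothesis,
$$N(Z,\rho)\gtrsim\rho^{d-m}N(H,\rho)\gtrapprox\rho^{-(m-k)}.$$
The matrix $g_I|_\Pi$ determines the length and the direction of $\pi p_I$, with Lipschitz constant $\lessapprox1$. So $N(\mathcal A,\rho)\gtrapprox\rho^{-k}$.

For the second, $N(H,\Delta)\lessapprox\Delta^{-k}$. So some ball of radius $\Delta$ meets $H$ in $\gtrapprox(K\Delta)^k$ cubes of side $1/K$. Since $N(H-H+H,1/K)\lessapprox K^k$, it follows that
$$N(Z,\Delta)\le N(H-H,\Delta)\lessapprox\Delta^{-k}.$$

For the third, suppose that it fails for $W\subset\Pi$. Let $P$ be the orthogonal projection onto $W$. In this paragraph all equalities hold up to errors $\lessapprox\Delta^{\epsilon_0}$. The projection $P$ commutes with the orthogonal matrices $O_i=R_{p_i}R_{p_0}$, for $1\le i<m$, and so with $O_i-O_i^t$. The latter is a multiple, of size $\gtrapprox1$, of the quarter turn in the plane spanned by $p_0,p_i$, extended by zero. Being symmetric, $P$ therefore acts as a scalar on this plane. All these planes contain $p_0$, so the scalars agree. Since $\lambda_1,\dots,\lambda_{m-1}\gtrapprox1$, it follows that $P$ is scalar on $\Pi$. This is impossible for a nonzero proper $W$.

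Theorem 5.3 now contradicts (5.1). ∎

## 6. The general case: sets near a sphere

Proposition 5.4 proves Theorem 1.3 for odd $d$. Let $d=2k$ be even.

**Lemma 6.1.** *There is a resonant pair lying within $h^\theta$ of an affine $k$-plane, for some $0<\theta\le1$.*

*Proof.* Apply Lemma 5.1(ii) to $X$, and then Proposition 5.4. This gives a resonant pair in which $X$ lies within $h^\theta$ of a $k$-sphere $\Sigma$. Next apply Lemma 5.1(ii) to $Y$, and Proposition 5.4 again. After decreasing $\theta$, we get a resonant pair in which each $y\in Y$ is also within $h^\theta$ of a $k$-sphere $\Sigma_y$ that is $h^\theta$-close to a dense subset of $X$.

Suppose that some $y\in Y$ has $\operatorname{dist}(y,\Sigma)\gtrapprox1$. Invert about a point of $\Sigma_y$ next to $y$. Then $\Sigma_y$ becomes a $k$-plane, and $\Sigma$ becomes a $k$-sphere of radius $\lessapprox1$.

Choose a unit vector that is orthogonal to this plane and parallel to the affine span of this sphere. It shows that the points within $O(h^\theta)$ of both lie within $h^{\theta/2-o(1)}$ of a possibly degenerate $(k-1)$-sphere. At the scale $\rho=h^{\theta/2}$ they have covering number $\lessapprox\rho^{-(k-1)}$. But they include the image of a dense set, which is a contradiction.

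So, along a subsequence, all of $Y$ lies within a fixed positive power of $h$ of $\Sigma$. Invert about a point of $\Sigma$ at distance $\sim1$ from both $X$ and $Y$, and restore the normalization of §1.2. ∎

Let $\Pi$ be the linear subspace parallel to this plane, let $\pi$ be the projection onto it, and put $K=h^{-\theta/10}$. Say that $Y$ is *flat at scale $r$* if, for each grid cube $J$ of side $r$, the set $Y\cap J$ lies within $h^{-o(1)}K^{-1/2}r$ of a translate of $\Pi$. By Lemma 6.1, $Y$ is flat at scale $K^{-2}$.

**Lemma 6.2** (Propagation of flatness). *Let $(X,Y)$ be as in Lemma 6.1, with $Y$ flat at a scale $r\in[K^3h,K^{-2}]$. Then some $Y''\subset Y$ is flat at scale $K^{-1/2}r$ and resonant with $X$.*

*Proof.* By Lemma 5.1(ii), it is enough to find a dense subset that is flat at the new scale. Apply Lemma 5.2(b), and fix one of the resulting cubes $J$. The $p_I$ lie within $h^{\theta-o(1)}$ of $\Pi$. Projecting them to $\Pi$ changes the $g_I$ by $O(1/K)$.

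The $p_I$ occupy $\gtrapprox K^k$ cubes of side $1/K$ in a ball of bounded radius in the $k$-dimensional space $\Pi$. So some ball of radius $K^{-1/2}$ contains $\gtrapprox K^{k/2}$ of these cubes. They cannot all lie in a thin spherical shell about the origin. Hence there are $I,I'\in\mathcal I$ with
$$|p_I-p_{I'}|\lesssim K^{-1/2},\qquad\big||p_I|-|p_{I'}|\big|\gtrapprox K^{-1/2}.$$
The matrix $T=g_I-g_{I'}$ preserves $\Pi$ and has norm $\lessapprox K^{-1/2}$. It is a difference of conformal matrices, so its least singular value is at least the difference of their norms. This is $\gtrapprox K^{-1/2}$.

By a *plate* we mean a translate of the $h^{-o(1)}/K$-neighbourhood of a ball of radius $h^{-o(1)}K^{-1/2}$ in $\Pi$. Flatness implies that $TH-TH$ lies in a plate. Moreover,
$$N(TH,1/K)\gtrapprox K^{k/2},\qquad N(H+TH,1/K)\lessapprox K^k,$$
the second bound because $TH\subset g_IH-g_{I'}H$. By Ruzsa's covering lemma, $H$ is covered by $\lessapprox K^{k/2}$ plates.

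Because we pruned at scale $r/K$, these plates, slightly enlarged, carry $\nu_J$-mass $\gtrapprox1$. Cut them along the rescaled grid of side $K^{-1/2}$. This produces $\lessapprox K^{k/2}$ pieces, so a proportion $\gtrapprox1$ of the mass lies in pieces of mass $\gtrapprox K^{-k/2}$.

Each grid cube has mass $\lessapprox K^{-k/2}$. So if we keep one such piece in each cube that has one, we retain mass $\gtrapprox1$. The union over $J$ of the retained points is dense, and is flat at scale $K^{-1/2}r$. ∎

*Proof of Theorem 1.3.* After a bounded number of applications of Lemma 6.2, $Y$ is flat at a scale $r$ with $K^{7/2}h\le r\le K^4h$. Apply Lemma 5.2(a) at this scale, with $K_1=K^{1/2}$ in place of $K$. Then $r'\ge K^{-7/2}$, so $\mu_I$ is supported within $O(K^{-6})$ of $\Pi$.

Up to a negligible error, $\hat\mu_I(K_1s)$ is therefore the Fourier transform of $\pi_*\mu_I$ at $K_1\pi s$. The measure $\pi_*\mu_I$ lives in $k$ dimensions and gives mass $\lessapprox K_1^{-k}$ to balls of radius $1/K_1$. By Plancherel's theorem in $\Pi$, the inequality $|\hat\mu_I(K_1s)|\gtrapprox1$ confines $\pi s$, for bounded $s$, to $h^{-o(1)}$ balls of radius $1/K_1$.

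On the other hand, $A_{IJ}$ preserves $\Pi$ up to $O(h^\theta)$. By flatness, $\nu_J$ is supported within $h^{-o(1)}/K_1$ of $\Pi$. So $\pi A_{IJ}(b-b')$ falls in any given ball of radius $1/K_1$ with probability $\lessapprox K_1^{-k}$. This contradicts Lemma 5.2(a). ∎

## 7. From the uncertainty principle to spectral gaps

We prove Corollary 1.4. The limit set $\Lambda\subset\mathbb S^d$ is $\delta$-regular at all scales below $1$, by Sullivan's estimates [Su].

We use the following result of Dyatlov and Zahl [DZ, Theorem 3]. Consider the operator on $\mathbb S^d$ with kernel $(2\pi h)^{-d/2}|x-y|^{2i/h}\chi(x,y)$. Suppose that for every $\varepsilon>0$ there is $\rho\in(0,1)$ with the following property: for all $C_1$ and all smooth $\chi$ supported off the diagonal, the operator cut off on both sides to the $C_1h^\rho$-neighbourhood of $\Lambda$ has norm $O(h^{\beta-\varepsilon})$. Then there is an essential spectral gap of every size less than $\beta$.

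Split $\chi$ into small pieces, and use for each a stereographic projection that is regular on its support. This changes the phase only by functions of one variable. The operator becomes $\mathcal B_{h/2}$, up to unimodular factors and a change of amplitude.

In such a chart, the $C_1h^\rho$-neighbourhood of $\Lambda$ is covered by $O(h^{-d(1-\rho)})$ translates of its $h/2$-neighbourhood. Each is the neighbourhood of an upper $\delta$-regular set, with a uniform constant. Apply Theorem 1.3 or Theorem 1.2 to each pair of translates, and take $\rho$ close to $1$. This proves (i) and (ii). For the last assertion, note that when $\delta\le d/2$ the limit set is upper $d/2$-regular. ∎
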